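\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbF}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\fm}{\mathfrak m}
\newcommand{\bC}{\mathbf C}
\newcommand{\wH}{\widehat H}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\St}{St}

\begin{document}

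\title[Moore spaces and the Steenrod algebra]{Equivariant Moore spaces and modules over the Steenrod algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{2020 {\it Mathematics Subject Classification.} Primary: 57S17; Secondary: 55S10, 20C10.}


\begin{abstract}
Let $G$ be a finite group. Steenrod's problem asks which $\bbZ G$-modules are realizable as the homology of a Moore $G$-space. We show that this problem contains the realization problem for modules over the Steenrod algebra. To every finite module $N$ over the mod $p$ Steenrod algebra we attach an explicit lattice for an elementary abelian $p$-group, and we prove that the lattice is realizable if and only if $N$ is the cohomology of a finite spectrum. For the single group $(\bbZ/2)^3$, Steenrod's problem includes the strong Kervaire invariant problem, and deciding realizability is NP-hard. We also show that a direct summand of a realizable lattice need not be realizable.
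\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $G$ be a finite group and let $R$ be $\bbZ$ or a field. A finitely generated $RG$-module $M$ is called \emph{realizable} if there is a $G$-CW-complex $X$ whose reduced homology over $R$ is concentrated in one dimension and is isomorphic there to $M$. Such an $X$ is a \emph{Moore $G$-space}. In 1960 Steenrod asked whether all $\bbZ G$-modules are realizable (see \cite{Swan}). This is true when $G$ has prime order \cite{Arnold}. Carlsson \cite{Carlsson} showed that it fails when $G$ contains $\bbZ/p\times\bbZ/p$, because the equivariant cohomology of a Moore $G$-space has to carry Steenrod operations. Benson and Habegger \cite{BH} turned this into a condition on the variety of the module. Further obstructions and examples are given in \cite{Kahn,Smith,Vogel}.

The problem that remains is to find a good algebraic characterization of the realizable modules. It is recorded as open by Yal\c{c}{\i}n \cite{Yalcin}, who studies finite Moore $G$-spaces all of whose fixed point sets are again Moore spaces. For a $p$-group he shows that the mod $p$ homology of such a space is an endo-permutation module generated by relative syzygies.

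In this paper we put no condition on the fixed point sets, and we give a negative answer to the characterization problem in three precise senses. Let $\cA$ denote the mod $p$ Steenrod algebra, and let $\xi_i$ and $\tau_i$ be the Milnor generators of its dual $\cA_*$.

\begin{definition}\label{def:level}
For $\ell\geq 1$, let $I_\ell\subset\cA_*$ be the ideal generated by $\xi_1,\dots,\xi_\ell$, together with $\tau_0,\dots,\tau_\ell$ if $p$ is odd. A finite graded $\cA$-module has \emph{level at most $\ell$} if it is annihilated by every operation of positive degree that vanishes on $I_\ell$.
\end{definition}

A nonzero operation of this kind has degree at least $p^{\ell+1}-1$, so every finite $\cA$-module has finite level. By a \emph{lattice} we mean a $\bbZ G$-module that is finitely generated and free over $\bbZ$. Our main theorem is as follows.

\begin{theorem}\label{thm:main}
Let $p$ be a prime, $\ell\geq1$ and $G=(\bbZ/p)^{\ell+2}$. To every finite $\cA$-module $N$ of level at most $\ell$ one can attach, by linear algebra, a $\bbZ G$-lattice $M(N)$ such that the following are equivalent.
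\begin{enumerate}
\item $N$ is the mod $p$ cohomology of a finite spectrum.
\item $M(N)$ is realizable by a finite-dimensional Moore $G$-space.
\item $M(N)$ is realizable.
\item $M(N)\otimes\bbF_p$ is realizable over $\bbF_p$.
\end{enumerate}
\end{theorem}

Thus a characterization of the realizable lattices for elementary abelian groups would decide the realizability of every finite module over the Steenrod algebra. Modules of level one already give the following.

\begin{corollary}\label{cor:Kervaire}
Let $G=(\bbZ/2)^3$. For each $j\geq3$ there is an explicit $\bbZ G$-lattice $M_j$ that is realizable if and only if the stable stem of dimension $2^{j+1}-2$ contains an element of Kervaire invariant one and order two.
\end{corollary}

So $M_j$ is realizable for $j\leq5$ (see \cite{Xu}), and it is not realizable for $j\geq 7$ by Hill, Hopkins and Ravenel \cite{HHR}. The realizability of the single lattice $M_6$ is the strong Kervaire invariant problem in dimension $126$.

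Our second result shows that realizability cannot be characterized by conditions that pass to direct summands, such as the vanishing of additive obstruction classes.

\begin{theorem}\label{thm:summand}
Every lattice $M(N)$ is a direct summand of a lattice that is realizable by a finite Moore $G$-space. In particular, for every prime $p$, the realizable lattices for $(\bbZ/p)^3$ are not closed under direct summands.
\end{theorem}

In complexity theory, a good characterization of a property is one that provides certificates, checkable in polynomial time, both when the property holds and when it fails. The third result shows that realizability has none unless $\mathrm{NP}=\mathrm{coNP}$.

\begin{theorem}\label{thm:NP}
Let $G=(\bbZ/2)^3$. It is NP-hard to decide whether a $\bbZ G$-lattice, given by a finite presentation, is realizable. The same holds for $\bbF_2G$-modules.
\end{theorem}

We make no claim about groups of rank two, or about whether Steenrod's problem is decidable.

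To prove these theorems we write $G=C\times E$ with $|C|=p$, and we inflate to $G$ a finite free complex over $E$. A Moore $G$-space for the resulting lattice has $C$-homotopy fixed points whose equivariant cohomology is a prescribed $H^*(E)$-module $\cM$. The lattice does not record any Steenrod operations on $\cM$. The main step is to build $\cM$ from $N$ so that \emph{every} compatible action of $\cA$ on $\cM$ gives back $N$ in the bottom degrees. Using Steenrod operations on equivariant cohomology as an obstruction is Carlsson's idea; for the realization of free chain complexes see also \cite{RS}. The passage to fixed points rests on theorems of Lannes \cite{Lannes} and Dwyer--Wilkerson \cite{DW}.

Section \ref{sect:prelim} collects background material. In Section \ref{sect:free} we reduce Steenrod's problem for certain lattices to a question about free $E$-spectra. The module $\cM$ is constructed in Section \ref{sect:rigid}. Theorem \ref{thm:main}, Corollary \ref{cor:Kervaire} and Theorem \ref{thm:summand} are proved in Section \ref{sect:proof}, and Theorem \ref{thm:NP} in Section \ref{sect:NP}.

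\section{Preliminaries on equivariant cohomology}\label{sect:prelim}

Throughout, $k=\bbF_p$ and $G=C\times E$, where $C=\bbZ/p$, $E=(\bbZ/p)^r$ and $r=\ell+1\geq2$. Cohomology has coefficients in $k$ unless stated otherwise, and it is reduced for pointed spaces and spectra. Except for Tate cohomology, graded vector spaces are bounded below and finite-dimensional in each degree. We use the Koszul sign rule.

Let $\cO=H^*(E)$, let $\fm$ be its ideal of elements of positive degree, and let $y_1,\dots,y_r\in\cO^2$ be the Euler classes of a basis of complex characters. Let $\cD=\cO\otimes\cA$ be the algebra in which $\theta\cdot a=\sum\pm\theta'(a)\theta''$ for $\theta\in\cA$ and $a\in\cO$, where $\sum\theta'\otimes\theta''$ is the coproduct of $\theta$. A $\cD$-module is an $\cO$-module with an action of $\cA$ satisfying the Cartan formula. The \emph{constant term} of $b\in\cD$ is its image $\bar b$ in $\cD/\fm\cD=\cA$.

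For a bounded below chain complex $K$ of $kE$-modules we put $H_E^*(K)=\Ext_{kE}^*(K,k)$. If the homology groups of $K$ are finite, then $K$ has a minimal free resolution, and $H^n_E(K)$ is dual to the space of generators in degree $n$. The part of this resolution in degrees $\leq m$ is the \emph{$m$-skeleton} of $K$. For a graded vector space $V$, let $V^\vee$ be its dual, regarded as a complex with zero differential and trivial action. Then $H_E^*(V^\vee)=\cO\otimes V$, and in the derived category
\begin{equation}\label{eq:trivial}
\Hom(V^\vee,U^\vee)=\Hom_{\cO}(\cO\otimes U,\cO\otimes V).
\end{equation}

An \emph{$E$-spectrum} is a spectrum $X$ with an $E$-action, taken up to equivariant maps that are equivalences of underlying spectra. We write $\bC(X;R)$ for its chain complex and $H^*_E(X)=H_E^*(\bC(X;k))$ for its Borel cohomology, which is a $\cD$-module. If the action is trivial, then $\bC(X;k)\simeq(H^*X)^\vee$. We say $X$ has \emph{finite type} if it is bounded below with finitely generated integral homology groups. It then has a cell structure with finitely many free $E$-cells in each dimension. It is \emph{finite free} if there is such a structure with finitely many cells.

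We also use the following standard consequence of minimal cell structures on $p$-complete spectra.

\vskip 5pt
$(*)$ If $X$ is bounded below and each $H^i(X)$ is finite, then for every $n$ the $\cA$-module $H^*(X)/H^{>n}(X)$ is the cohomology of a finite spectrum.
\vskip 5pt

Let $\St(G)$ be the quotient of the bounded derived category of finitely generated $\bbZ G$-modules by the perfect complexes. Every object of $\St(G)$ is isomorphic to a lattice, and morphisms between lattices are homomorphisms modulo those that factor through a projective module (see \cite{Buchweitz}). The Tate cohomology $\wH^*(K)=\bigoplus_n\Hom_{\St(G)}(K,k[n])$ agrees with $H^*_G(K\otimes^{L} k)$ in large degrees. Since $G$ is a $p$-group, it vanishes only when $K=0$ in $\St(G)$.

Let $B$ be a bounded complex of finitely generated free $\bbZ E$-modules, regarded as a complex of $\bbZ G$-modules on which $C$ acts trivially. A generator $t\in H^2(C;\bbZ)$ gives an isomorphism $B\to B[2]$ in $\St(G)$, because it does so for $\bbZ[G/C]$. As $pt=0$, multiplication by $p$ is zero on $B$. Hence
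\begin{equation}\label{eq:inflate}
B\otimes k\cong B\oplus B[1]\ \text{ in }\St(G),\qquad \wH^*(B)=\wH^*(C)\otimes H_E^*(B\otimes k),
\end{equation}
where $\wH^*(C)=H^*(C)[t^{-1}]$.

\begin{definition}\label{def:MB}
Suppose $B$ lies in degrees $\leq m$, and let $\Pi$ be the periodic free resolution of $\bbZ$ over $\bbZ C$. We define $M_B$ to be the cokernel of the differential $(B\otimes\Pi)_{m+2}\to(B\otimes\Pi)_{m+1}$.
\end{definition}

Since $B\otimes\Pi$ is a free $\bbZ G$-resolution of $B$, the module $M_B$ is a lattice and $M_B[m+1]\cong B$ in $\St(G)$.

\begin{lemma}\label{lem:Moore}
Let $Z$ be a finite free $E$-spectrum and let $M$ be a $\bbZ G$-lattice. If $M$ is isomorphic in $\St(G)$ to a shift of $\bC(Z;\bbZ)$, then $M$ is realizable by a finite-dimensional Moore $G$-space. If $M$ is a retract of such a shift, then $M$ is a direct summand of a lattice realizable by a finite Moore $G$-space.
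\end{lemma}

\begin{proof}
A suspension of $Z$ comes from a finite, simply connected, pointed $E$-complex, which we regard as a $G$-complex. For any large $n$, attaching finitely many free $G$-cells makes it $(n-1)$-connected and $n$-dimensional. We obtain a finite Moore $G$-space $X$ with homology a lattice $M'$. As $\bC(Z;\bbZ)$ has period two in $\St(G)$, we may choose $n$ so that $M'$ is isomorphic to the given shift.

If $M$ is a retract of $M'$ in $\St(G)$, it is a summand of the sum of $M'$ and a free module of finite rank. This sum is realized by wedging $X$ with freely permuted spheres.

If $M\cong M'$ in $\St(G)$, then $M\oplus P_1\cong M'\oplus P_2$ with $P_i$ projective. Each $P_i$ has a resolution of length one by free modules of countable rank. It is therefore the homology of a pointed Moore $G$-space $X_i$ with free cells in dimensions $n$ and $n+1$. By the Hurewicz theorem the inclusion $P_1\to M'\oplus P_2$ is induced by a $G$-map $X_1\to X\vee X_2$. Its mapping cone realizes $M$.
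\end{proof}

Moore $G$-spaces may be infinite-dimensional, so we need Smith theory for homotopy fixed points.

\begin{theorem}[Lannes, Dwyer--Wilkerson]\label{thm:Lannes}
Let $X$ be the double suspension of a pointed $C$-space with finite mod $p$ homology. Let $\widehat X$ be its $p$-completion and put $Z=\widehat X^{hC}$. Then $H^*(Z)$ is finite, and the evaluation map $EC_+\wedge Z\to\widehat X$ induces an isomorphism on $H_C^n$ for all large $n$.
\end{theorem}

\begin{proof}
By \cite{DW}, the natural map $H_C^*(X)\to H^*(C)\otimes\Fix H_C^*(X)$ is an isomorphism after inverting $t$. In particular $\Fix H_C^*(X)$ is finite. It vanishes in degrees $0$ and $1$, because $\Fix$ commutes with suspension. Hence \cite[Theorem 3.2.4 and \S4.9]{Lannes} identifies it with $H^*(Z)$ through the evaluation map. These results are recalled in \cite[\S\S2--3]{OY}.
\end{proof}

\section{Free complexes and Moore $G$-spaces}\label{sect:free}

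In this section we show that, for suitable $B$, the realizability of $M_B$ is a question about $E$-spectra. We then give a way to produce such complexes $B$ from presentations of $\cO$-modules.

\begin{definition}
A nonzero finite graded $\cO$-module is \emph{Schurian} if all its endomorphisms of degree zero are scalars.
\end{definition}

The next lemma is a variant of the uniqueness of gradings on an indecomposable module, due to Gordon and Green \cite{GG}.

\begin{lemma}\label{lem:KS}
Let $\cM$ be Schurian, and let $\cM'$ be a finite graded $\cO$-module.
\begin{enumerate}
\item The graded $H^*(G)$-module $\wH^*(C)\otimes\cM$ has a local endomorphism ring.
\item If $\wH^*(C)\otimes\cM'\cong\wH^*(C)\otimes\cM$, then $\cM'$ is isomorphic to a shift of $\cM$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\varepsilon_j$ span $\wH^j(C)$. A homomorphism $\wH^*(C)\otimes\cM\to\wH^*(C)\otimes\cM'$ has the form $\sum_j\varepsilon_{-j}\otimes\varphi_j$ with $\varphi_j\in\Hom^j_\cO(\cM,\cM')$.

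An endomorphism of $\cM$ of nonzero degree is nilpotent, so no composite of two of them is a nonzero scalar. Thus $J=\bigoplus_{j\neq0}\End^j_\cO(\cM)$ is an ideal. It is nilpotent, since a sufficiently long nonzero product of homogeneous elements of $J$ would contain a consecutive subproduct of degree zero. The ring in (1) is therefore the sum of $k$ and a nilpotent ideal.

For (2), write an isomorphism and its inverse as $\sum\varepsilon_{-j}\otimes\varphi_j$ and $\sum\varepsilon_j\otimes\psi_{-j}$. For some $j$ both $\varepsilon_j\varepsilon_{-j}$ and the scalar $\psi_{-j}\varphi_j$ are nonzero. In particular $j$ is even if $p$ is odd. Then $\varphi_j$ is injective, and it is bijective because $\dim\cM=\dim\cM'$.
\end{proof}

\begin{proposition}\label{pro:reduction}
Let $B$ be a bounded complex of finitely generated free $\bbZ E$-modules such that $\cM=H_E^*(B\otimes k)$ is Schurian.
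\begin{enumerate}
\item If $B\otimes k\simeq\bC(Z;k)$ for a finite free $E$-spectrum $Z$, then $M_B$ is realizable by a finite-dimensional Moore $G$-space.
\item If $M_B\otimes k$ is realizable over $k$, then there is a bounded below $E$-spectrum $Z$ with $H^*(Z)$ finite and $H_E^*(Z)\cong\cM$ as $\cO$-modules.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $e$ be an endomorphism of $B$ in $\St(G)$. By \eqref{eq:inflate} and Lemma \ref{lem:KS}, either $e$ or $1-e$ is an isomorphism on Tate cohomology, and hence an isomorphism. So $B$ has a local endomorphism ring, and the same holds for $B'=\bC(Z;\bbZ)$. By \eqref{eq:inflate} we have $B\oplus B[1]\cong B'\oplus B'[1]$. Thus the identity of $B$ is a sum of two maps, factoring through $B'$ and $B'[1]$, and one of them is invertible. It follows that $B\cong B'$ or $B\cong B'[1]$. Now apply Lemma \ref{lem:Moore}.

(2) Let $X$ realize $M_B\otimes k$. After suspending, we may assume $X$ is the double suspension of a pointed $G$-space. The space $Z=\widehat X^{hC}$ carries an action of $E$, and $\cM'=H_E^*(Z)$ is finitely generated over $\cO$ by Theorem \ref{thm:Lannes}. Let $Y$ be the cofibre of the $G$-map $EC_+\wedge Z\to\widehat X$. There is a long exact sequence
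$$\cdots\to H^*_G(Y)\to H^*_G(X)\to H^*(C)\otimes\cM'\to H_G^{*+1}(Y)\to\cdots.$$
By Theorem \ref{thm:Lannes}, $H_C^*(Y)$ is finite. The Serre spectral sequence then shows that $H_G^*(Y)$ is finitely generated over $\cO$.

In large degrees $H_G^*(X)$ agrees with a shift of $\wH^*(C)\otimes\cM$, so it is annihilated by $\fm^c$ for some $c$. By exactness, $\fm^c(H^*(C)\otimes\cM')=H^*(C)\otimes\fm^c\cM'$ is finitely generated over $\cO$. This forces $\fm^c\cM'=0$, so $\cM'$ is finite. Now $H_G^*(Y)$ is annihilated by $\fm^{2c}$, so it is finite too. Inverting $t$, we find that $\wH^*(C)\otimes\cM'$ is isomorphic to a shift of $\wH^*(C)\otimes\cM$. By Lemma \ref{lem:KS}, a shift of the suspension spectrum of $Z$ has the required properties.
\end{proof}

Let $f\colon\cO\otimes U\to\cO\otimes V$ be an $\cO$-linear map and let $m$ be an integer. By \eqref{eq:trivial}, $f$ determines maps $V^\vee\to U^\vee$ and $V^\vee\to(U^{\leq m})^\vee$. We denote their fibres by $K$ and $K_0$, and we let $P$ be the $m$-skeleton of $K_0$.

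\begin{proposition}\label{pro:truncate}
Suppose that the restriction of $f$ to $\cO\otimes U^{\leq m}$ is injective in degrees $\leq m+1$.
\begin{enumerate}
\item $H_E^*(P)$ is the quotient of $\coker f$ by its elements of degree $>m$.
\item If $K\simeq Q\otimes k$ for a bounded below complex $Q$ of finitely generated free $\bbZ E$-modules, then $P\simeq B\otimes k$ for a bounded such complex $B$.
\item If $K\simeq\bC(X;k)$ for an $E$-spectrum $X$ of finite type, then $P\simeq\bC(Z;k)$ for a finite free $E$-spectrum $Z$.
\item If $K$ is a retract of $\bC(X;k)$ for such an $X$, then $P$ is a retract of $\bC(Z;k)$ for a finite free $E$-spectrum $Z$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (1) follows from the long exact sequence for $K_0$.

There is a triangle $K\to K_0\to(U^{>m})^\vee$. As $P$ is free and lies in degrees $\leq m$, the map $P\to K_0$ lifts to $K$. The induced map $H^n_E(K)\to H^n_E(P)$ is bijective for $n<m$ and surjective for $n=m$. So $P$ is a subcomplex of the minimal resolution of $K$ which agrees with it below degree $m$ and is a direct summand in degree $m$.

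In (2), the complex $Q\otimes k$ is the sum of this minimal resolution and of contractible complexes $kE\to kE$. Adding to $P$ those contractible summands that lie in degrees $\leq m$, we get a subcomplex $P'\simeq P$ which agrees with $Q\otimes k$ below degree $m$. Lift a basis of $P'_m$ to $Q_m$. Let $B_m$ be the free module on the lifted elements, with the differential inherited from $Q$. Put $B_n=Q_n$ for $n<m$ and $B_n=0$ for $n>m$. Then $B\otimes k=P'$.

For (3), take $Q$ to be the cellular chain complex of $X$. Each lifted element is a $\bbZ E$-linear combination of $m$-cells. Attaching free cells to the $(m-1)$-skeleton of $X$ along the same combinations of attaching maps gives $Z$.

For (4), let $Z$ be the $m$-skeleton of $X$. For dimension reasons $P\to K\to\bC(X;k)$ factors through $\bC(Z;k)$, and $\bC(Z;k)\to\bC(X;k)\to K\to K_0$ factors through $P$. The composite $P\to P$ is a map over $K_0$. As $H_E^*(K_0)\to H_E^*(P)$ is surjective, this composite is the identity on $H_E^*(P)$, so it is an equivalence.
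\end{proof}

\section{A module that determines its Steenrod operations}\label{sect:rigid}

Let $N$ be a finite $\cA$-module of level at most $\ell$, shifted so that it lies in degrees $0,\dots,\delta$. We also allow an auxiliary graded vector space $W$ in the same degrees, and a finite list of graded subspaces $S\subset N\oplus W$. These are needed only in Section \ref{sect:NP}. For Theorem \ref{thm:main}, we take $W=0$ and the list is empty.

Choose a power $q$ of $p$ with $q\geq\delta+3$, and put
$$m_0=2q-2,\qquad m_1=2q+2\delta.$$
For $m_0\leq d\leq m_1$, let $T_d$ be the free $\cA$-module on a generator $e_d$ of degree $d$, modulo its elements of degree $>m_1$. Put
$$V=N\oplus W\oplus\bigoplus_dT_d,\qquad F=\cO\otimes V,\qquad F_0=\cO\otimes\Bigl(N\oplus\bigoplus_dT_d\Bigr).$$
Note that $F_0$ is a $\cD$-module. The \emph{test elements} of degree $d$, for $m_0\leq d\leq m_1$, are $e_d$ and the elements $e_d+x$, where $x$ runs over fixed bases of $(\cO\otimes N)^d$ and of $(\cO\otimes T_{d'})^d$ for $d'<d$. Let $R_1,\dots,R_s$ be the list of the submodules $\cD\rho\subset F_0$, one for each test element $\rho$, followed by the submodules $\cO\otimes S$. We have $s\geq2$.

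Choose a power $q'$ of $p$ with $q'>m_1+1$, and put
$$\mu_i=y_1^{q'(i-1)}y_2^{q'(s-i)}\quad(1\leq i\leq s),\qquad h=2q'(s-1),\qquad m=m_1+h.$$
Each $\mu_i$ has degree $h$. Operations of positive degree at most $m_1$ annihilate the $\mu_i$, so they commute with multiplication by $\mu_i$ on every $\cD$-module.

\begin{definition}\label{def:M}
We define $\cM$ to be the finite graded $\cO$-module
$$\cM=F\Big/\Bigl(\sum_{i=1}^s\mu_iR_i+F^{>m}\Bigr).$$
\end{definition}

\begin{lemma}\label{lem:range} The following hold.
\begin{enumerate}
\item $\cM^n=F^n$ for $n\leq2m_1$.
\item The sum $\sum_i\mu_iF^n$ is direct for $n\leq m_1+1$. Hence, for $n\leq m_1$, an element $x\in F^n$ lies in $R_i$ if and only if $\mu_ix=0$ in $\cM$.
\item If $\rho$ is a test element of degree $d$, then $b\mapsto b\rho$ is injective on $\cO\otimes\cA^{\leq m_1-d}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) holds because $h>2m_1$. For (2), note that $F$ is a free graded $k[y_1,y_2]$-module on generators of nonnegative degree, and elements of degree at most $m_1+1$ involve $y_1$ and $y_2$ only with exponents less than $q'$. For (3), the component of $b\rho$ in $\cO\otimes T_d$ is $be_d$.
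\end{proof}

The level of $N$ enters through the following lemma.

\begin{lemma}\label{lem:Dickson}
Let $b\in\cD$ be homogeneous. Suppose there are $b',b''\in\cD$ such that $ba=ab'$ for all $a\in\cO^1$ and $ba=ab''$ for all $a\in\cO^2$. Then the constant term $\bar b$ vanishes on $I_\ell$.
\end{lemma}

\begin{proof}
If $p=2$, let $x_1,\dots,x_r$ be a basis of $\cO^1$ and put $\overline\cO=\cO$. If $p$ is odd, let $x_i=y_i$ and put $\overline\cO=\cO/(\cO^1)$. In both cases $\overline\cO=k[x_1,\dots,x_r]$, and we compute in $\overline\cO\otimes\cA$. For $\theta\in\cA$ and $\alpha\in\cA_*$, define $\theta\cap\alpha\in\cA$ by $\langle\theta\cap\alpha,\gamma\rangle=\langle\theta,\alpha\gamma\rangle$, and extend this $\overline\cO$-linearly in $\theta$. Milnor's formula \cite{Milnor} for the action of $\cA$ on $x_i$ gives
$$bx_i=\sum_{n\geq0}x_i^{p^n}(b\cap\xi_n),\qquad \xi_0=1.$$
By hypothesis the left side is $x_ib^*$, where $b^*$ does not depend on $i$. So the additive polynomial
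$$\sum_{n\geq0}(b\cap\xi_n)X^{p^n}-b^*X$$
vanishes at $x_1,\dots,x_r$, and hence at every point $v$ of their $k$-linear span. It is therefore divisible by the monic polynomial $\prod_v(X-v)$, which is congruent to $X^{p^r}$ modulo $(x_1,\dots,x_r)$. Thus $\bar b\cap\xi_n=0$ for $1\leq n\leq r-1=\ell$.

If $p$ is odd, choose $u_i\in\cO^1$ with $\beta u_i=y_i$. In $\overline\cO\otimes\cA$ we have
$$0=u_ib'=bu_i=\pm\sum_{n\geq0}y_i^{p^n}(b\cap\tau_n).$$
The same argument gives $\bar b\cap\tau_n=0$ for $0\leq n\leq\ell$.
\end{proof}

\begin{proposition}\label{pro:rigid}
Let $\varphi\colon F_0\to F$ be $\cO$-linear of degree $j$, where $0\leq j\leq\delta$. Suppose that $\varphi$ maps $(\cD\rho)^n$ into $\cD\rho$ for every test element $\rho$ and every $n\leq m_1-j$. If $j=0$, then $\varphi$ is a scalar multiple of the inclusion. If $j>0$, then $\varphi(N)\subset\fm F$.
\end{proposition}

\begin{proof}
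Let $m_0\leq d\leq m_1-j$. By Lemma \ref{lem:range}(3) there is a unique $b_d\in\cD^j$ with $\varphi(e_d)=b_de_d$. We claim that
\begin{equation}\label{eq:bd}
\varphi(x)=b_dx\qquad\text{for all }x\in F_0^d.
\end{equation}
It is enough to consider those $x$ for which $e_d+x$ is a test element. If $x\in\cO\otimes T_{d'}=\cD e_{d'}$, then $\varphi(x)\in\cO\otimes T_{d'}$ by hypothesis. If $x\in\cO\otimes N$, then $\varphi(x)\in\cO\otimes(N\oplus W)$, since $\varphi(N)$ lies in degrees at most $2\delta<m_0$. In either case $\varphi(x)$ has no component in $\cO\otimes T_d$. By hypothesis $\varphi(e_d+x)=b(e_d+x)$ for some $b\in\cD^j$. Comparing components in $\cO\otimes T_d$ gives $b=b_d$, and \eqref{eq:bd} follows.

Let $j=0$, so that the $b_d$ are scalars. Applying \eqref{eq:bd} to $ae_d$ with $0\neq a\in\cO^1$ gives $b_{d+1}=b_d$. Thus $\varphi$ is one and the same scalar on all the $T_d$. Applying \eqref{eq:bd} to $y_1^qw$ shows that it is this scalar on every $w\in N$.

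Let $j>0$, and let $w\in N$ be homogeneous. Put $d=2q+|w|$, so that $m_0+2\leq d\leq m_1-j$. Operations of degree at most $\delta$ commute with multiplication by $y_1^q$, so
$$y_1^q\varphi(w)=\varphi(y_1^qw)=b_d(y_1^qw)=y_1^q\,b_dw.$$
Hence $\varphi(w)=b_dw\equiv\bar b_dw$ modulo $\fm F$. For $a\in\cO^i$ with $i=1,2$, equation \eqref{eq:bd} gives
$$b_d\,a\,e_{d-i}=\varphi(ae_{d-i})=(-1)^{ij}a\,b_{d-i}\,e_{d-i}.$$
By Lemma \ref{lem:range}(3), $b_da=(-1)^{ij}ab_{d-i}$ in $\cD$. By Lemma \ref{lem:Dickson}, $\bar b_d$ vanishes on $I_\ell$. As it has positive degree and $N$ has level at most $\ell$, we get $\bar b_dw=0$.
\end{proof}

\begin{corollary}\label{cor:rigid} The module $\cM$ has the following properties.
\begin{enumerate}
\item Every endomorphism of $\cM$ of degree zero lifts to an endomorphism of $F$ that is a scalar on $F_0$ and preserves each $R_i$ in degrees $\leq m_1$. In particular, $\cM$ is Schurian if $W=0$.
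\item Let $*$ be any action of $\cA$ on $\cM$ that satisfies the Cartan formula. Then the induced action on $\cM/(\fm\cM+\cM^{>\delta})=N\oplus W$ extends the given action on $N$ and preserves each subspace $S$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (1) follows from Lemma \ref{lem:range}(1),(2) and Proposition \ref{pro:rigid}.

For (2), let $\pi\colon F_0\to\cM$ be the projection. Since $F_0$ and $(\cM,*)$ are $\cD$-modules, $\cA$ acts on $\Hom^*_\cO(F_0,\cM)$ by conjugation. Let $\varphi_\theta$ be the result of applying $\theta$ to $\pi$. Writing $\chi$ for the antipode, we have $\varphi_1=\pi$ and
$$\varphi_\theta(x)=\sum\theta'*\pi(\chi(\theta'')x),\qquad\theta*\pi(x)=\sum\varphi_{\theta'}(\theta''x).$$
Let $\theta$ have degree $j$, where $0<j\leq\delta$. By Lemma \ref{lem:range}(1), $\varphi_\theta$ lifts uniquely to an $\cO$-linear map $F_0\to F$. Suppose $R_i=\cD\rho$, and let $x\in R_i$ have degree at most $m_1-j$. Each $\chi(\theta'')(\mu_ix)=\mu_i\chi(\theta'')x$ lies in $\mu_iR_i$, so
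$$\mu_i\varphi_\theta(x)=\varphi_\theta(\mu_ix)=0\quad\text{in }\cM.$$
By Lemma \ref{lem:range}(2), $\varphi_\theta(x)\in R_i$. Proposition \ref{pro:rigid} now gives $\varphi_\theta(N)\subset\fm\cM$. The formula for $\theta*\pi(x)$ shows that $\theta*w\equiv\theta w$ modulo $\fm\cM$ for all $w\in N$.

Finally, if $R_i=\cO\otimes S$ and $x\in S$, then $\mu_i(\theta*x)=\theta*(\mu_ix)=0$ in $\cM$. Hence $\theta*x\in\cO\otimes S$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sect:proof}

In this section $W=0$ and $R_i=\cD\rho_i$, where $\rho_1,\dots,\rho_s$ are the test elements. We first construct the lattice $M(N)$.

Let $U$ be the free $\cA$-module on generators $\iota_i$ of degree $h+|\rho_i|$. Then $\cO\otimes U$ is the free $\cD$-module on the $\iota_i$. Define a $\cD$-linear map
$$f\colon\cO\otimes U\to\cO\otimes V,\qquad f(\iota_i)=\mu_i\rho_i.$$
For $a\in\cO$ and $|\theta\iota_i|\leq m$ we have $f(a\otimes\theta\iota_i)=\mu_i\cdot a\theta\rho_i$. By Lemma \ref{lem:range}(2),(3), the map $f$ satisfies the hypothesis of Proposition \ref{pro:truncate}. Let $K$ and $P$ be as in that proposition. Then $H_E^*(P)=\cM$.

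\begin{lemma}\label{lem:lift}
We have $K\simeq Q\otimes k$ for a bounded below complex $Q$ of finitely generated free $\bbZ E$-modules.
\end{lemma}

\begin{proof}
As a module over the exterior algebra $\Lambda(\beta)$ on the Bockstein, $V$ is the cohomology of a wedge of spheres and mod $p$ Moore spectra. Let $L$ be the integral chain complex of this wedge, with trivial $E$-action. Then $\Ext^*_{\bbZ E}(L,k)=\cO\otimes V$, compatibly with Bocksteins.

Choose a homogeneous basis $\{\theta_\nu\}$ of $\cA$ as a free left $\Lambda(\beta)$-module. The classes $f(\theta_\nu\iota_i)$ define a map
$$L\longrightarrow\prod_{\nu,i}k[\,|\theta_\nu\iota_i|\,]$$
in the derived category of $\bbZ E$. Up to sign, the components of its derived reduction mod $p$ are the classes $f(\theta_\nu\iota_i)$ and their Bocksteins $f(\beta\theta_\nu\iota_i)$. So this reduction is the map $V^\vee\to U^\vee$ determined by $f$. Take $Q$ to be a free resolution of the fibre of the displayed map.
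\end{proof}

\begin{definition}
Let $B$ be the complex obtained from $Q$ by Proposition \ref{pro:truncate}(2), so that $B\otimes k\simeq P$. We define $M(N)=M_B$.
\end{definition}

The construction involves choices of bases, and any choices will do. By Corollary \ref{cor:rigid}(1), Proposition \ref{pro:reduction} applies to $B$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
It is clear that (2) implies (3). As $M(N)$ is a lattice, (3) implies (4).

Assume (1). By $(*)$ each $T_d$ is the cohomology of a finite spectrum, so $V=H^*(Y)$ for a finite spectrum $Y$. Give $Y$ the trivial $E$-action. The classes $\mu_i\rho_i\in H_E^*(Y)$ define a map of $E$-spectra
$$Y\longrightarrow\bigvee_i\Sigma^{|\iota_i|}Hk$$
to a wedge of Eilenberg--Mac Lane spectra. It induces $f$ on Borel cohomology. Its fibre $X$ has finite type, and $\bC(X;k)\simeq K$ by \eqref{eq:trivial}. By Proposition \ref{pro:truncate}(3), $B\otimes k$ is the chain complex of a finite free $E$-spectrum. Proposition \ref{pro:reduction}(1) now gives (2).

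Assume (4). By Proposition \ref{pro:reduction}(2) there is a bounded below $E$-spectrum $Z$ with $H^*(Z)$ finite and $H_E^*(Z)=\cM$. The inclusion $N\subset\cM$ defines a map $\bC(Z;k)\to N^\vee$. The induced map $\cO\otimes N\to\cM$ is bijective in degrees less than $m_0$, so the cone has no equivariant cohomology in these degrees. Since $E$ is a $p$-group, the lowest nonzero homology group of a complex has nonzero coinvariants. Hence the cone has no homology below degree $m_0$, and $N\to H^*(Z)$ is bijective in degrees $\leq\delta$.

The restriction map $H_E^*(Z)\to H^*(Z)$ commutes with Steenrod operations and annihilates $\fm\cM$. It therefore induces an isomorphism of $\cA$-modules
$$\cM/(\fm\cM+\cM^{>\delta})\cong H^*(Z)/H^{>\delta}(Z).$$
By Corollary \ref{cor:rigid}(2), the left side is $N$ with its given action. Now $(*)$ gives (1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Kervaire}]
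Put $n=2^{j+1}$. Let $N_j$ have a basis $a,b,c$ in degrees $0,n-1,n$, with $\Sq^na=c=\Sq^1b$ and with all decomposable operations acting as zero. An operation of degree $2^i$ acts through its value on $\xi_1^{2^i}$, so $N_j$ has level at most one. Put $M_j=M(N_j)$.

It is classical that $N_j$ is realizable exactly when the required element exists, and we recall why. At the prime $2$, a realization has the form $S^0\cup_\theta e^{n-1}\cup_2e^n$. Such a complex exists for a given $\theta$ if and only if $2\theta=0$. In it, the factorization of Adams \cite{Adams} reads $\Sq^na=\Sq^1\Phi_{j,j}\,a$. So $\Sq^na\neq0$ if and only if $\theta$ is detected by the secondary operation $\Phi_{j,j}$. By Browder \cite{Browder}, this means that $\theta$ has Kervaire invariant one.
\end{proof}

\begin{example}
Let $p$ be odd. The module dual to $\Lambda(\tau_0,\dots,\tau_\ell)\subset\cA_*$ has level at most $\ell$, because its coaction involves only generators of index at most $\ell$. A finite spectrum with this cohomology is a Smith--Toda complex $V(\ell)$ \cite{Toda}. So the existence of $V(\ell)$ is equivalent to the realizability of one lattice for $(\bbZ/p)^{\ell+2}$.
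\end{example}

\begin{proof}[Proof of Theorem \ref{thm:summand}]
Let $X_V$ and $X_U$ be the generalized Eilenberg--Mac Lane spectra with homotopy groups $V^\vee$ and $U^\vee$ and trivial action. Their Borel cohomologies are the free $\cD$-modules $\cD\otimes V$ and $\cD\otimes U$. There is a map of $E$-spectra $g\colon X_V\to X_U$ with $g^*(b\otimes u)=b\,f(u)$, where $f(u)$ is regarded as an element of $\cO\otimes V\subset\cD\otimes V$. Consider the $\cO$-linear maps
$$\cO\otimes U\to\cD\otimes U\to\cO\otimes U,\qquad\cO\otimes V\to\cD\otimes V\to\cO\otimes V$$
given by inclusion followed by the action of $\cD$. As $f$ is $\cD$-linear, they exhibit $f$ as a retract of $g^*$. By \eqref{eq:trivial}, the map $V^\vee\to U^\vee$ is then a retract of $\bC(g;k)$ in the derived category.

Let $X$ be the fibre of $g$. Completing the two commutative squares to maps of triangles gives maps $K\to\bC(X;k)\to K$. Their composite is an equivalence by the five lemma. By Proposition \ref{pro:truncate}(4), $P$ is a retract of $\bC(Z;k)$ for a finite free $E$-spectrum $Z$. Now $\bC(Z;k)\simeq\bC(Z\wedge S/p;\bbZ)$, and $B$ is a retract of $P$ in $\St(G)$ by \eqref{eq:inflate}. The first assertion follows from Lemma \ref{lem:Moore}.

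For the second, take $N$ to be the two-dimensional module on which $\Sq^{16}$, or $P^p$ if $p$ is odd, is nonzero. It has level at most one, and it is not the cohomology of a spectrum \cite{Adams,Liulevicius}.
\end{proof}

\section{The complexity of Steenrod's problem}\label{sect:NP}

In this section $p=2$, $\ell=1$ and $\delta=4$. We use the following theorem of Peeters \cite{Peeters}: it is NP-hard to decide whether a partially filled $n\times n$ matrix $\Gamma$ over $\bbF_2$ can be completed to a matrix of rank at most three. Such a completion exists if and only if the partially filled matrices
$$A_0=\begin{pmatrix}\Gamma\\ *\end{pmatrix}\quad\text{and}\quad A_2=\begin{pmatrix}I_n&*\end{pmatrix},$$
of sizes $(n+3)\times n$ and $n\times(n+3)$, have completions with $A_2A_0=0$. We will encode this equation as the Adem relation $\Sq^2\Sq^2=\Sq^3\Sq^1$.

Let $N$ have a basis $a_0,a_2,b_2,b_4$, indexed by degree. The only nonzero operations of positive degree are $\Sq^2a_0=a_2$ and $\Sq^2b_2=b_4$. This module has level at most one. Let $W$ have components $\bbF_2^n$, $\bbF_2^{n+3}$, $\bbF_2^n$ in degrees $0,2,4$. We regard $A_i$ as a partially specified map $W^i\to W^{i+2}$. For a nonzero $v\in(N\oplus W)^i$ and a linear form $\lambda$ on $(N\oplus W)^{i+2}$, put
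$$S(v,\lambda)=kv\oplus\ker\lambda\oplus(N\oplus W)^{>i+2}.$$
An action of $\cA$ on $N\oplus W$ preserves $S(v,\lambda)$ if and only if $\lambda(\Sq^2v)=0$. We use the following list of subspaces, where $w$ and $w'$ denote basis vectors of $W$ and stars denote dual basis vectors.
\begin{enumerate}
\item[(a)] $S(w,0)$ and $S(w+z,0)$ for each $w$, where $z\in\{a_0,a_2,b_4\}$ has the degree of $w$.
\item[(b)] $S(w,z^*)$ for each $w$ and each basis vector $z\in N$ of degree $|w|+2$.
\item[(c)] $S(w+ca_0,{w'}^*+a_2^*)$ for each prescribed entry $c$ of $A_0$ in row $w'$ and column $w$, and $S(w+cb_2,{w'}^*+b_4^*)$ for each such entry of $A_2$.
\end{enumerate}
An action that extends the action on $N$ preserves all these subspaces if and only if $\Sq^2$ maps $W$ to itself by completions of $A_0$ and $A_2$.

Let $\cM$ be the module of Definition \ref{def:M} for these data. It is Schurian. Indeed, by Corollary \ref{cor:rigid}(1) an endomorphism of degree zero is a scalar $c$ on $F_0$. By (a), both $w$ and $w+z$ are eigenvectors, so it is also $c$ on $W$.

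Define $f\colon\cO\otimes U\to\cO\otimes V$ as in Section \ref{sect:proof} for the test elements. For each $R_i=\cO\otimes S$, add to $U$ a summand $\Sigma^hS$, on which $f$ is $\mu_i$ times the inclusion. By Lemma \ref{lem:range}, Proposition \ref{pro:truncate} applies and $H_E^*(P)=\cM$. Lemma \ref{lem:lift} remains valid if we set $\beta=0$ on $W$. This is because each new component of $f$ is the reduction of an integer matrix multiplied by an integral Euler class. We obtain a complex $B$ with $B\otimes k\simeq P$, and a lattice $M_\Gamma=M_B$.

\begin{proposition}\label{pro:NP}
If $A_0$ and $A_2$ have completions with $A_2A_0=0$, then $M_\Gamma$ is realizable. If $M_\Gamma\otimes\bbF_2$ is realizable over $\bbF_2$, then such completions exist.
\end{proposition}

\begin{proof}
Suppose $M_\Gamma\otimes\bbF_2$ is realizable. By Proposition \ref{pro:reduction}(2) and Corollary \ref{cor:rigid}(2), the action on $N$ extends to an action on $N\oplus W$ preserving all the listed subspaces. Thus $\Sq^2$ gives completions of $A_0$ and $A_2$. Their product is zero because $\Sq^2\Sq^2=\Sq^3\Sq^1$ and $W$ lies in even degrees.

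Conversely, suppose completions with $A_2A_0=0$ are given. Attach $2$-cells to a wedge of copies of $S^0$ by the Hopf map $\eta$, so that $\Sq^2$ is $A_0$. The obstruction to attaching $4$-cells so that $\Sq^2$ is $A_2$ is $\eta^2$ times the product of the two matrices, which is zero. Wedging the result with $C\eta\vee\Sigma^2C\eta$ gives a finite spectrum $Y_0$ with cohomology $N\oplus W$.

Let $S=S(v,\lambda)$ be in our list, with $v$ of degree $i$. As $GL_d(\bbZ)\to GL_d(\bbF_2)$ is surjective for all $d$, we can choose the cells of $Y_0$ so that $S$ is spanned by the duals of some of them. The remaining cells form a subcomplex. The only point to check is that, when $\lambda\neq0$, the $(i+2)$-cell corresponding to $\lambda$ is attached trivially to the $i$-cell dual to $v$. This is the condition $\lambda(\Sq^2v)=0$. So there is a quotient map $Y_0\to Y_S$ inducing the inclusion of $S$.

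Let $\mu$ be the monomial assigned to $\cO\otimes S$, and let $\zeta$ be a complex representation of $E$ with Euler class $\mu$. By the Thom isomorphism, $\bC(Y_S\wedge S^\zeta;k)\simeq(\Sigma^hS)^\vee$. The map $Y_0\to Y_S\to Y_S\wedge S^\zeta$ induces the component of $f$ belonging to $S$. Let $Y$ be the wedge of $Y_0$ with finite spectra realizing the $T_d$. These maps, together with the maps to Eilenberg--Mac Lane spectra given by the test elements, define a map of $E$-spectra out of $Y$ that induces $f$. Propositions \ref{pro:truncate}(3) and \ref{pro:reduction}(1) show that $M_\Gamma$ is realizable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:NP}]
By Proposition \ref{pro:NP}, each of $M_\Gamma$ and $M_\Gamma\otimes\bbF_2$ is realizable if and only if $\Gamma$ has a completion of rank at most three. It remains to see that a presentation of $M_\Gamma$ can be computed in polynomial time.

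The numbers $q$ and $q'$, the modules $T_d$ and the test elements do not depend on $\Gamma$, and $s$ and $m$ are $O(n^2)$. Only degrees up to $m+2$ of the complexes in Lemma \ref{lem:lift} are needed. In these degrees their standard free resolutions over $\bbZ E$ have polynomial rank and bounded entries. A chain map representing the map in that lemma is a solution of one system of linear equations over $\bbZ$ of polynomial size, so it can be found in polynomial time. This gives $Q$. The passage from $Q$ to $B$ is linear algebra over $\bbF_2$, and Definition \ref{def:MB} gives the presentation.
\end{proof}

\begin{remark}
Let $\widetilde G$ be a finite group with a split surjection onto $G$. By inflating and restricting actions, we see that a $\bbZ G$-module is realizable if and only if its inflation to $\widetilde G$ is. So Theorems \ref{thm:main}, \ref{thm:summand} and \ref{thm:NP} hold for all such groups.
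\end{remark}

\end{document}
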